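\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\FFF}{\mathbf{F}}
\newcommand{\KKK}{\mathbf{K}}
\newcommand{\LLL}{\mathbf{L}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cr}{\operatorname{Cr}}
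\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}
\def\ge{\geqslant}
\def\le{\leqslant}

\title{Jordan property for threefolds over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a threefold over a finite field of characteristic at least~$5$. We show that the birational automorphism group of $X$ is not Jordan if and only if $X$ is birational to the product of a curve and the projective plane. In particular, a geometrically unirational threefold over such a field is rational if and only if its birational automorphism group is not Jordan.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The finite subgroups of the group $\Bir(X)$ of birational selfmaps of a variety $X$ can rarely be listed. One can still ask whether all of them are close to being abelian, and what it means for $X$ if they are not.

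\begin{definition}[{\cite[Definition~2.1]{Popov}}]
A group $\Gamma$ is \emph{Jordan} if for some number $J$ every finite subgroup of $\Gamma$ has a normal abelian subgroup of index at most~$J$.
\end{definition}

Over an algebraically closed field of characteristic zero, the threefolds with non-Jordan group $\Bir(X)$ were classified by Yu.\,Prokhorov and C.\,Shramov in~\cite{PS18}. None of them is rationally connected; this relies on the boundedness of Fano varieties with terminal singularities.

The study of the same question over the field $\FFF_q$ of $q$ elements was started in~\cite{PS23}, where the Cremona group $\Cr_2(\FFF_q)=\Bir(\PP^2)$ was shown to be Jordan. A.\,Zaitsev~\cite{Zaitsev} extended this to all geometrically irreducible surfaces over $\FFF_q$. He also observed that $\Cr_3(\FFF_q)$ is not Jordan, because it contains $\PGL_3(\FFF_q(t))$. We show that in dimension three this construction accounts for all failures of the Jordan property.

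\begin{theorem}\label{theorem:main}
Let $q$ be a power of a prime $p\ge 5$, and let $X$ be a geometrically irreducible threefold over $\FFF_q$. The following conditions are equivalent.
\begin{enumerate}
\item The group $\Bir(X)$ is not Jordan.
\item The threefold $X$ is birational over $\FFF_q$ to $C\times\PP^2$ for some curve~$C$.
\end{enumerate}
If they do not hold, then every finite subgroup of $\Bir(X)$ has an abelian $p$-subgroup whose index is bounded in terms of~$X$.
\end{theorem}

A curve of genus zero over a finite field is a projective line. Thus we obtain a group-theoretic criterion of rationality.

\begin{corollary}
In the setting of Theorem~\ref{theorem:main}, suppose that $X$ does not dominate a curve of positive genus; this holds, for instance, if $X$ is geometrically unirational. Then $X$ is rational over $\FFF_q$ if and only if $\Bir(X)$ is not Jordan. In particular, $X$ is rational as soon as $\Bir(X)$ has a subgroup abstractly isomorphic to $\Cr_3(\FFF_q)$.
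\end{corollary}

Theorem~\ref{theorem:main} is false for $p=2$, see Example~\ref{example:char2}. We do not know whether it holds for $p=3$, and our method does not give a classification in higher dimensions.

The main obstacle in the proof is the case of Fano threefolds. Their boundedness was recently established by J.\,Liu and X.\,Jiang in sufficiently large characteristic, see~\cite{Jiang} and the references therein. We do not use this result. Instead we prove the following alternative, which holds for all $p\ge 5$. Negative fibrations are defined at the end of this section.

\begin{theorem}\label{theorem:Fano}
For every prime $p\ge 5$ there is a constant $N(p)$ with the following property. Let $Y$ be a projective threefold over $\bar{\FFF}_p$ with terminal $\QQ$-factorial singularities such that $-K_Y$ is semiample and big, and let $Y^+$ be its anticanonical model. Then at least one of the following holds.
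\begin{enumerate}
\item For some $m$ the linear system $|-mK_Y|$ defines a birational map, and $(-mK_Y)^3\le N(p)$.
\item There is a negative fibration of $Y$ preserved by all automorphisms of the scheme $Y^+$, including those acting non-trivially on~$\bar{\FFF}_p$.
\end{enumerate}
\end{theorem}

\medskip
Here is an outline of the argument. The Minimal Model Program and Theorem~\ref{theorem:Fano} show that a large finite group $G\subset\Bir(X)$ has a subgroup of bounded index preserving a fibration into conics or del Pezzo surfaces. Hence $G$ is a $p$-group up to bounded index. If it is far from abelian, we find two successive conic fibrations whose generic fibers have automorphisms of order~$p$. Such conics are split, which gives the birational map to $C\times\PP^2$.

To prove Theorem~\ref{theorem:Fano} we study base loci of pluri-anticanonical divisors that are very singular at a generic point. Producing a fibration from such loci by differentiation is an idea of \cite{EKL} and~\cite{HK}. In positive characteristic we have to differentiate on the variety itself, as in the zero estimates of transcendence theory. Vanishing theorems are replaced by the trace of Frobenius, following~\cite{MS}. Two-dimensional fibers are treated by comparing discrepancies with those on a bounded model, an idea taken from~\cite[\S4]{Birkar}. The treatment of conic bundles follows the pattern of \cite{PS23} and~\cite{Zaitsev}.

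Section~\ref{section:groups} contains preliminary bounds for finite groups, and Section~\ref{section:examples} contains examples. Sections~\ref{section:CB} and~\ref{section:DP} deal with conic bundles and del Pezzo fibrations. In Section~\ref{section:loci} we study base loci, and in Section~\ref{section:Fano} we prove Theorem~\ref{theorem:Fano}. Theorem~\ref{theorem:main} is proved in Section~\ref{section:MMP}.

Our conventions are as follows. Outside Section~\ref{section:examples} we assume that $p\ge 5$, and we write $\kk=\bar{\FFF}_q$. Varieties over $\FFF_q$ are geometrically irreducible. We use resolution of singularities of surfaces~\cite{Lipman} and threefolds~\cite{CP} freely. A \emph{fibration} of a threefold $X$ is a subfield $\KKK$ of its function field that contains the ground field, has transcendence degree $1$ or $2$ over it, and is algebraically closed in the function field. The \emph{generic fiber} is a regular projective model of the function field of $X$ over~$\KKK$. The fibration is \emph{negative} if the canonical class of the generic fiber is not pseudo-effective. A negative fibration of transcendence degree $2$ is a \emph{conic fibration}; since $p\ne 2$, its generic fiber is a smooth conic.

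\section{Groups}\label{section:groups}

This section gathers some standard bounds. The first one is a version of Minkowski's theorem, cf.~\cite{Serre}.

\begin{lemma}\label{lemma:Minkowski}
Let $\KKK$ be the function field of a variety over $\FFF_q$, and let $G\subset\GL_n(\KKK)$ be a finite group. Then the index of a Sylow $p$-subgroup of $G$ divides $|\GL_n(\FFF_q)|$.
\end{lemma}

\begin{proof}
Specialization at any point of a suitable dense open subset of the variety is injective on~$G$. By the Lang--Weil estimate, $G$ embeds into $\GL_n(\FFF_{q^r})$ for some prime $r>|G|$. Let $\ell\neq p$ be a prime dividing~$|G|$. Since $r$ is coprime to $\ell(\ell-1)$, the numbers $q^{ri}-1$ and $q^i-1$ have the same $\ell$-adic valuation for every~$i$.
\end{proof}

\begin{lemma}\label{lemma:conic}
Let $Q$ be a smooth conic over a field of characteristic $p$, and let $P\subset\Aut(Q)$ be a finite $p$-group. Then $P$ is abelian. If $P$ is non-trivial, then $Q\cong\PP^1$.
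\end{lemma}

\begin{proof}
Over the algebraic closure, $P$ is conjugate to a group of translations. A non-trivial translation has a unique fixed point. It gives a closed point of $Q$ with purely inseparable residue field, and so of odd degree. A conic with such a point is split.
\end{proof}

\begin{lemma}\label{lemma:curves}
Let $X$ be a variety over $\FFF_q$. The orders of the groups $\Aut(C)$ are bounded, where $C$ runs over the smooth projective curves over $\FFF_q$ dominated by~$X$.
\end{lemma}

\begin{proof}
The genus of $C$ is at most the dimension of the Albanese variety of~$X$. There are finitely many curves of given genus over $\FFF_q$, and each has finitely many automorphisms over~$\FFF_q$.
\end{proof}

\begin{lemma}[{cf.~\cite{PS14}}]\label{lemma:minimal}
Let $X$ be a projective surface or threefold over $\FFF_q$ with terminal singularities and nef canonical class. Then the finite subgroups of $\Bir(X)$ have bounded order.
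\end{lemma}

\begin{proof}
By the negativity lemma, birational selfmaps of $X$ are isomorphisms in codimension~$1$. So $\Bir(X)$ acts on the class group of $X$, which is finitely generated because the ground field is finite. Finite groups of automorphisms of a finitely generated abelian group have bounded order. The kernel of the action preserves the class of a very ample divisor $H$, and hence embeds into the finite group $\PGL(H^0(X,H))$.
\end{proof}

\section{Examples}\label{section:examples}

Here we construct non-Jordan groups. In this section $p$ is any prime.

\begin{lemma}\label{lemma:wreath}
Let $Q$ be a conic over a field $\KKK$ of characteristic $p$ such that $\Aut(Q)$ has arbitrarily large finite subgroups. Then $\Bir(Q\times\PP^1)$ is not Jordan.
\end{lemma}

\begin{proof}
Let $V\subset\Aut(Q)$ be finite. By the normal basis theorem, the additive group of $\KKK(Q)$ contains a copy $M$ of the $V$-module $\FFF_p[V]$. Letting $M$ act by translations in the coordinate on $\PP^1$, we embed $M\rtimes V$ into $\Bir(Q\times\PP^1)$. An abelian subgroup contained in $M$ has index at least~$|V|$. Any other abelian subgroup meets $M$ inside the fixed space of a non-trivial element of $V$, so its index is at least~$p^{|V|/2}$.
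\end{proof}

\begin{example}[{cf.~\cite{Zaitsev}}]\label{example:product}
Let $C$ be a curve over $\FFF_q$. The projective line over $\FFF_q(C)$ has arbitrarily large finite groups of translations. By Lemma~\ref{lemma:wreath}, the group $\Bir(C\times\PP^2)$ is not Jordan.
\end{example}

\begin{example}\label{example:char2}
Let $p=2$, and let $C$ be a curve of positive genus. Choose a quaternion division algebra $\mathcal{D}$ over $\KKK=\FFF_q(C)$, and let $Q$ be the corresponding conic. The algebra $\mathcal{D}$ contains a purely inseparable quadratic extension $\LLL$ of~$\KKK$. Hence $\Aut(Q)=\mathcal{D}^*/\KKK^*$ contains the infinite elementary abelian $2$-group $\LLL^*/\KKK^*$. Let $X\to C$ be a threefold with generic fiber $Q\times\PP^1$. Then $\Bir(X)$ is not Jordan. A birational map $X\dashrightarrow C'\times\PP^2$ would identify $C$ with $C'$ and make $Q\times\PP^1$ rational over~$\KKK$. This is impossible because $Q(\KKK)=\varnothing$.
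\end{example}

\section{Conic bundles}\label{section:CB}

We now treat the groups that preserve a conic fibration.

\begin{proposition}\label{proposition:CB}
Let $X$ be a threefold over $\FFF_q$ that is not birational to the product of a curve and~$\PP^2$. Then every finite group $G\subset\Bir(X)$ preserving a conic fibration has an abelian $p$-subgroup of index bounded in terms of $X$ only.
\end{proposition}

\begin{proof}
Write the fibration as $\FFF_q(S)$, where $S$ is a smooth projective surface, and let $Q$ be its generic fiber. Let $G_S$ be the image of $G$ in $\Bir(S)$, and let $G_Q\subset\Aut(Q)\subset\GL_3(\FFF_q(S))$ be the kernel. By Lemmas~\ref{lemma:Minkowski} and~\ref{lemma:conic}, the group $G_Q$ has an abelian $p$-subgroup of bounded index. So we are done whenever $|G_S|$ is bounded.

Suppose that $K_S$ is pseudo-effective. We claim that $X$ has no other conic fibration. Take a conic fibration with base $S'$, and a smooth projective model of $X_{\kk}$ with morphisms to $S_{\kk}$ and~$S'_{\kk}$. Its tangent bundle is globally generated on a general fiber $\ell\cong\PP^1$ over~$S'_{\kk}$. The morphism to $S_{\kk}$ is separable, so the pull-back of $T_S$ to $\ell$ is nef. Suppose that $\ell$ is not contracted in $S_{\kk}$. Then its map to $S_{\kk}$ is a power of Frobenius followed by a map $g\colon\PP^1\to S_{\kk}$ with non-zero differential. The bundle $g^*T_S$ is nef and contains $\OO(2)$, so $\deg g^*K_S<0$. This is impossible for a curve through a general point, and the claim follows. Thus $S$ does not depend on $G$ up to birational equivalence, and $|G_S|$ is bounded by Lemma~\ref{lemma:minimal}.

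Suppose that $K_S$ is not pseudo-effective. Regularize the action of $G_S$ and run the equivariant Minimal Model Program, see \cite[Theorem~2.7]{Mori}. We may then assume that $G_S\subset\Aut(S)$, and that $S$ is a del Pezzo surface or an equivariant conic bundle over a curve~$C$. In the first case $G_S$ acts faithfully on $H^0(S,-3K_S)$, so $|G_S|\le|\GL_{55}(\FFF_q)|$.

In the second case, by Lemma~\ref{lemma:curves} we may assume that $G$ acts trivially on~$C$. Then $G_S\subset\Aut(Q')$ for the generic fiber $Q'$ of $S\to C$. By Lemma~\ref{lemma:Minkowski} applied to $G_Q$ and $G_S$, a Sylow $p$-subgroup $P$ of $G$ has bounded index. If $p$ divided both $|G_Q|$ and $|G_S|$, then $Q$ and $Q'$ would be split by Lemma~\ref{lemma:conic}, and $X$ would be birational to $C\times\PP^2$. So $P$ embeds into $\Aut(Q)$ or $\Aut(Q')$, and is abelian.
\end{proof}

\section{Del Pezzo surfaces over non-perfect fields}\label{section:DP}

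The generic fiber of a del Pezzo fibration need not be smooth. In this section we show that a non-abelian $p$-group acting on it nevertheless produces a ruling.

\begin{proposition}\label{proposition:DP}
Let $C$ be a curve over $\FFF_q$, and set $\KKK=\FFF_q(C)$. Let $S$ be a projective surface over $\KKK$ with canonical singularities, ample anticanonical class, and $H^0(S,\OO_S)=\KKK$. Then every finite group $G\subset\Aut(S)$ has a $p$-subgroup $P$ of index bounded in terms of $q$ with the following property. Either $P$ is abelian, or it preserves a subfield $\LLL\supset\KKK$ such that $\KKK(S)=\LLL(y)$ for an element $y$ transcendental over~$\LLL$.
\end{proposition}

\begin{proof}
Since $p\ge 5$, the surface $\bar S=S_{\bar{\KKK}}$ is a normal del Pezzo surface with Du Val singularities, see \cite[Theorem~3.7]{BT}. The group $G$ acts faithfully on $H^0(S,-3K_S)$, which has dimension at most~$55$. By Lemma~\ref{lemma:Minkowski}, a Sylow $p$-subgroup $P$ has bounded index.

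If $K_S^2=1$, then $P$ acts faithfully on the base of the anticanonical pencil. Indeed, an elliptic curve has no automorphism of order $p\ge 5$ fixing the origin. Hence $P$ is abelian.

If $K_S^2=2$, then $P$ embeds into $\PGL_3(\bar{\KKK})$ and preserves the branch quartic of the anticanonical double cover. Suppose that $P$ is not abelian. Being conjugate to a group of unitriangular matrices, it contains a transvection. This element preserves all lines through some point $o$, and on a general such line all its orbits other than $\{o\}$ have length $p>4$. So the quartic is a union of lines through~$o$. Then the singularities of $\bar S$ are not Du Val, a contradiction.

Let $K_S^2\ge 3$, and let $\tilde S$ be the minimal resolution of~$\bar S$. Replacing $P$ by a subgroup of bounded index, we may assume that it acts trivially on $\Pic(\tilde S)$. Suppose that $P$ is not abelian. Then $\tilde S\not\cong\PP^1\times\PP^1$. So either $\bar S\cong\PP(1,1,2)$, or there is a $P$-equivariant birational morphism $\tilde S\to\PP^2$. Choose a non-trivial central element $\gamma$ of $P$ lying in~$[P,P]$. In suitable coordinates on $\PP(1,1,2)$ or $\PP^2$, it is the member $\gamma_1$ of a one-parameter group
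\[
\gamma_s\colon(x_0:x_1:x_2)\mapsto\big(x_0:x_1:x_2+s\,h(x_0,x_1)\big).
\]
Anticanonical sections are represented by forms of degree at most $3$ in~$x_2$. On such forms $\gamma_s$ depends on $s$ as a polynomial of degree at most~$3$. Since $p>3$, interpolation gives
\[
\gamma_s=\sum_{i=0}^3\binom{s}{i}(\gamma-1)^i.
\]
The right hand side acts on $H^0(S,-K_S)$ and is defined over~$\KKK$. As $-K_S$ is very ample, we obtain a non-trivial action of the additive group on $S$ over $\KKK$, and it commutes with~$P$. Its field of invariants $\LLL$ has the required property by \cite[Theorem~10]{Rosenlicht}.
\end{proof}

\section{Base loci}\label{section:loci}

In this section and the next, $Y$ is a threefold over $\kk$ as in Theorem~\ref{theorem:Fano}, and $A=-K_Y$. The singularities of $Y$ are isolated. Fix an algebraically closed field $\Omega$ of infinite transcendence degree over~$\kk$. A point $x\in Y(\Omega)$ is \emph{generic} if it lies on no proper subvariety defined over~$\kk$. All generic points are conjugate under $\Aut(\Omega/\kk)$. Sections of divisors are taken over $\Omega$ unless stated otherwise. Let
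\[
\varepsilon=\inf_{C\ni x}\frac{A\cdot C}{\mult_xC}>0
\]
be the Seshadri constant of $A$ at a generic point~$x$; the infimum is taken over irreducible curves.

For $r=p^e$ and a Weil divisor $D$, the trace of the $e$-th power of Frobenius, that is, the iterated Cartier operator, is a map
\[
\Tr\colon H^0(K_Y+rD)\longrightarrow H^0(K_Y+D).
\]
At a smooth point it is locally surjective. For an ideal $I$ it sends $I^{[r]}\omega$ to $I\omega$, where $I^{[r]}$ is generated by the $r$-th powers of the elements of~$I$.

\begin{lemma}[{cf.~\cite{MS}}]\label{lemma:birational}
If $j\varepsilon>8$, then $|(j-1)A|$ defines a birational map.
\end{lemma}

\begin{proof}
Let $x\neq y$ be generic points, and choose a rational $\theta$ with $4/j<\theta<\varepsilon/2$. The divisor $A-\theta(E_x+E_y)$ is ample on the blow up of $Y^+$ at $x$ and~$y$. By Serre vanishing, $H^0(aA)$ surjects onto $\OO/\mm_x^{\theta a}\oplus\OO/\mm_y^{\theta a}$ for all sufficiently divisible~$a$. Every large multiple of $A$ has a non-zero section over $\kk$, and such a section vanishes neither at $x$ nor at~$y$. So for large $r$ the sections of $K_Y+rjA=(rj-1)A$ realize all jets modulo $\mm_x^{4r}$ and $\mm_y^{4r}$ simultaneously. In dimension three one has $\mm^{4r}\subset(\mm^2)^{[r]}$. Applying $\Tr$, we see that the sections of $K_Y+jA$ realize all jets modulo $\mm_x^2$ and $\mm_y^2$ simultaneously. Thus the map is immersive at generic points and separates them.
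\end{proof}

Let $m$ be the smallest integer with $(m+1)\varepsilon>8$, and set $L=mA$. Then $|L|$ defines a birational map. In particular $m\ge 1$, and
\[
m\varepsilon\le 8.
\]
Fix $D\in|L|$ defined over $\kk$, and put $R_a=H^0(Y_\Omega,aD)$. These are spaces of rational functions, and $R_a\subset R_{a+1}$. Choose $f_1,f_2,f_3\in R_1$ that form a separating transcendence basis of~$\kk(Y)$. Let $\partial^{[I]}$ be the Hasse derivatives with respect to them, so that the Taylor expansion of a function $g$ is $\sum_I\partial^{[I]}(g)v^I$.

The ramification divisor $\mathrm{Ram}$ of the map $(1:f_1:f_2:f_3)\colon Y\dashrightarrow\PP^3$ satisfies
\[
\mathrm{Ram}\le\dv(df_1\wedge df_2\wedge df_3)+4D\sim(4m-1)A.
\]
By Lemma~\ref{lemma:birational}, the system $|(m+1)A|$ is non-empty. So there is a function $J\in\kk(Y)^*$ with $\dv(J)+5D\ge\mathrm{Ram}$.

\begin{lemma}\label{lemma:derivative}
One has $J^{2|I|}\partial^{[I]}(R_a)\subset R_{a+11|I|}$.
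\end{lemma}

\begin{proof}
Let $\OO$ be the local ring of a prime divisor on $Y_\Omega$. Choose \'etale coordinates $z$ near its generic point, and let $w$ be the coordinates on a standard chart of $\PP^3$ containing the image of this point. Then $\delta=\det(\partial w/\partial z)$ is a local equation of $\mathrm{Ram}$. The formula
\[
\tau(g)=\sum_I\delta^{2|I|}\partial^{[I]}(g)v^I
\]
defines the unique homomorphism $\Omega(Y)\to\Omega(Y)[[v]]$ that lifts the identity and sends $f_i$ to $f_i+\delta^2v_i$. Translations are automorphisms of $\PP^3$, so $\tau(w)-w$ has entries in $\delta^2(v)\OO[[v]]$.

Consider the equation $w(z+\delta y)=\tau(w)$ in the unknown vector~$y$. Subtract $w$, multiply by the adjugate of $\partial w/\partial z$, and divide by~$\delta^2$. The equation takes the form $y+O(y^2)=h$, with coefficients in $\OO$ and with the entries of $h$ in $(v)\OO[[v]]$. So it has a solution with entries in $(v)\OO[[v]]$. By the uniqueness of $\tau$ we get $\tau(\OO)\subset\OO[[v]]$.

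If $\pi$ is a uniformizer and $b\ge 1$, it follows that the coefficient of $v^I$ in $\tau(\pi)^{-b}$ has a pole of order at most $b+|I|$. Hence for $g\in R_a$ the poles of $\partial^{[I]}(g)$ are bounded by $(a+|I|)D+2|I|\,\mathrm{Ram}$. It remains to multiply by $J^{2|I|}$.
\end{proof}

Let $U\subset Y$ be the set of smooth points outside $D$ at which $J\neq 0$. The functions $f_i$ are \'etale coordinates on~$U$. For $y\in U(\Omega)$ and a positive integer $t$, let $B_t(y)\subset U_\Omega$ be the set of common zeros of all functions
\[
s\in R_a,\quad a\ge 1,\quad\text{such that}\quad\ord_ys\ge ta.
\]
These closed sets contain $y$ and increase with~$t$. For positive integers $u$ and $t$ we write
\[
u*t=u+t+11ut.
\]

\begin{corollary}\label{corollary:propagation}
Let $z\in B_t(y)$. If $s\in R_a$ and $\ord_ys\ge(u*t)a$, then $\ord_zs\ge ua$. Consequently, $B_u(z)\subset B_{u*t}(y)$.
\end{corollary}

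\begin{proof}
If $|I|\le ua$, then $J^{2|I|}\partial^{[I]}(s)$ lies in $R_{(1+11u)a}$ and has order at least $t(1+11u)a$ at~$y$. So it vanishes at~$z$.
\end{proof}

Let $d(t)$ be the dimension of $B_t(x)$ at $x$, where $x$ is generic. This is a non-decreasing function of~$t$. Every curve $C\ni x$ with $L\cdot C<9\mult_xC$ lies in the closure of $B_9(x)$. Since $m\varepsilon\le 8$, we have $d(9)\ge 1$.

\begin{lemma}\label{lemma:fibration}
Suppose that $d(t)=d(t*t)=d\in\{1,2\}$. Then $B_t(x)$ has a unique $d$-dimensional component through~$x$; denote its closure by $Z\subset Y_\Omega$. The functions in $\kk(Y)$ that are constant on $Z$ form a fibration $\KKK$ of transcendence degree $3-d$, which is preserved by all automorphisms of the scheme~$Y^+$. If $\kk(Y)$ is embedded into $\Omega$ by evaluation at $x$, then $Z$ is the smallest subvariety defined over $\bar{\KKK}$ that contains~$x$.
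\end{lemma}

\begin{proof}
Take any such component $Z$, and let $y$ be a generic point of $Z$ over $\overline{\kk(x)}$. Then $Z$ is a component of $B_{t*t}(x)$, and is the only one containing~$y$. The point $y$ is generic in $Y$, and $B_t(y)\subset B_{t*t}(x)$ by Corollary~\ref{corollary:propagation}. So $B_t(y)$ has exactly one $d$-dimensional component through $y$, namely~$Z$. Moreover, $y$ is generic on this component over the algebraic closure of its field of definition.

The points $x$ and $y$ are conjugate, so the same two statements hold for~$x$. By uniqueness, the field of definition of $Z$ lies in the perfect closure of~$\kk(x)$. It has transcendence degree $3-d$, and $\KKK$ consists of the elements of $\kk(x)$ algebraic over it. Finally, the germ of $B_t(x)$ at $x$ depends only on the anticanonical ring. This gives the invariance of~$\KKK$.
\end{proof}

\section{Fano threefolds}\label{section:Fano}

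In this section we show that the fibration of Lemma~\ref{lemma:fibration} is negative if $d(t)$ stays constant on a long enough interval. We begin with one-dimensional fibers. Set $T_1=96*9$.

Suppose that $d(T_1)=1$, and apply Lemma~\ref{lemma:fibration} with $t=9$. The curve $Z$ is smooth at~$x$. It is the only curve $C\ni x$ with $L\cdot C<9\mult_xC$, and hence $A\cdot Z=\varepsilon$. Let $\tilde Z$ be its normalization, and let $g(\tilde Z)$ be the genus. Let $(\OO_Z,\mm)$ be the two-dimensional regular local ring of $Y_\Omega$ at the generic point of~$Z$. We trivialize $A$ at this point.

\begin{lemma}\label{lemma:lifting}
Suppose that $d(T_1)=1$. For a positive integer $k$, let $n$ be the smallest integer with $n\varepsilon>k+\frac12$, and set $V_k=H^0((n-1)A)$, so that
\begin{equation}\label{eq:degree}
(n-1)A\cdot Z\le k+\tfrac12.
\end{equation}
Let $z,w$ generate $\mm$, and let $1\le i\le 5$. Then there is a space $\Phi\subset\Omega(Z)$ such that the image of $V_k$ in $\OO_Z/(z^i,w)$ contains $z^{i-1}\Phi$. One has $\dim\Phi\ge k$, and the moving part of the linear system on $\tilde Z$ defined by $\Phi$ has degree at least $2g(\tilde Z)+k-1$.
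\end{lemma}

\begin{proof}
The curve $Z$ is a component of $B_{T_1}(x)$. So for some $a$ there is a subspace $W\subset R_a$ of functions of order at least $T_1a$ at $x$ that generates an $\mm$-primary ideal in~$\OO_Z$. By Corollary~\ref{corollary:propagation}, one has $W\subset\mm^{96a}$.

Let $r=p^e$ be large; below, $O(1)$ denotes quantities bounded independently of~$r$. Set $\mathfrak{q}=(z^{ir},w^r)$, so that $\mm^{6r}\subset\mathfrak{q}$. Take a product of the largest possible number of elements of $W$ that does not lie in~$\mathfrak{q}$. It belongs to $R_b$ with $b\le r/16$. Its class modulo $\mathfrak{q}$ is annihilated by $W$, and so by a fixed power of~$\mm$. The ideal $\mm$ is generated by sections of a fixed multiple of~$L$. Multiplying by boundedly many of these, we obtain
\[
s\in H^0(bL),\qquad b\le r/16+O(1),\qquad s\equiv hz^{ir-1}w^{r-1}\pmod{\mathfrak{q}},
\]
where $h$ is a unit of~$\OO_Z$.

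Let $s'$ run over $H^0((rn-bm-1)A)$. Since $m\varepsilon\le 8$, the degree of this divisor on $Z$ is at least $(n\varepsilon-\frac12)r-O(1)$. The curve $Z$ maps birationally to its image in $Y^+$, where $A$ is ample. By Serre vanishing, the restrictions of the sections $s'$ contain a complete linear system on $\tilde Z$ of degree at least $(n\varepsilon-\frac12)r-O(1)$. Here the bounded loss accounts for the conductor and for the Cartier index of~$A$.

The product $ss'$ is a section of $K_Y+rnA$, so $\Tr(ss')\in V_k$. Complete $z,w$ to local coordinates by a separating coordinate $y$ on~$Z$, and absorb into $h$ the unit coming from the trivializations. The formula for the Cartier operator on monomials gives
\[
\Tr(ss')\equiv z^{i-1}\cdot\frac{\Tr_{\tilde Z}(hs'\,dy)}{dy}\pmod{(z^i,w)}.
\]
The forms $hs'\,dy$ include all of $H^0(\tilde Z,K_{\tilde Z}+D')$ for some divisor $D'$ with $\deg D'>kr$. Let $\Phi\,dy$ be the image of this space under $\Tr_{\tilde Z}$.

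For every point $o\in\tilde Z$ one has $H^1(K_{\tilde Z}+D'-kr\,o)=0$. So the sections of the Frobenius push-forward $F^e_*\OO(K_{\tilde Z}+D')$ realize all $(k-1)$-jets at~$o$. The trace maps this sheaf onto the line bundle $\OO(K_{\tilde Z}+\lceil D'/r\rceil)$, whose degree is at least $2g(\tilde Z)+k-1$. Thus $\Phi\,dy$ generates this line bundle and has dimension at least~$k$.
\end{proof}

\begin{proposition}\label{proposition:curves}
If $d(T_1)=1$, then $\KKK$ is a conic fibration.
\end{proposition}

\begin{proof}
Lemma~\ref{lemma:lifting} with $k=i=1$ and inequality~\eqref{eq:degree} give $2g(\tilde Z)\le 3/2$. So $\tilde Z\cong\PP^1$.

Next we show that $Z$, with its reduced structure, is defined over~$\kk(x)$. Suppose that it is not. Then there are purely inseparable extensions $\kk(x)\subset\LLL\subset\LLL'$ with $[\LLL':\LLL]=p$ such that $Z$ is defined over $\LLL'$ but not over~$\LLL$. Let $Z_0\subset Y_{\LLL}$ be the reduced image of~$Z$. The ring $\LLL(Z_0)\otimes_{\LLL}\LLL'$ is not reduced, so it is isomorphic to $\LLL'(Z)[\xi]/(\xi^p)$. Therefore the ideal of $(Z_0)_\Omega$ in $\OO_Z$ equals $(z^p,w)$ for suitable generators $z,w$ of~$\mm$.

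The sections in $V_1$ of order at least $2$ at $x$ form a subspace of codimension at most $4$ defined over~$\LLL$. By~\eqref{eq:degree} they vanish on $Z$, and hence lie in $(z^p,w)\subset(z^5,w)$. On the other hand, Lemma~\ref{lemma:lifting} provides sections in $V_1$ whose images in $\OO_Z/(z^5,w)$ have orders $0,1,2,3,4$. These five images are linearly independent, a contradiction.

It follows that $Z$ is defined over $\kk(x)\cap\bar{\KKK}=\KKK$. In other words, the generic fiber of $\KKK$ is geometrically integral. By Lemma~\ref{lemma:lifting} and~\eqref{eq:degree}, the restriction of $V_3$ to $Z$ has dimension at least $3$ and degree at most~$3$. So it maps $Z$ birationally, over $\KKK$, onto a curve of degree at most~$3$. Hence the regular generic fiber has arithmetic genus at most~$1$. By Tate's theorem~\cite{Tate}, this genus differs from $g(\tilde Z)=0$ by a multiple of $(p-1)/2\ge 2$. So it equals~$0$.
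\end{proof}

For two-dimensional fibers we need two facts about regular surfaces.

\begin{lemma}\label{lemma:resolution}
For every $N$ there is a positive integer $c=c(N,p)$ with the following property. Let $\Sigma$ be a geometrically integral surface of degree at most $N$ in a projective space over~$\kk(t)$. Then there are a regular projective surface $W$, a birational morphism $W\to\Sigma$, and a very ample divisor $H$ on $W$ such that $|cM-H|\neq\varnothing$. Here $M$ is the pull-back of the hyperplane class.
\end{lemma}

\begin{proof}
Suppose that there are surfaces $\Sigma_i$ for which no $c\le i$ works. They belong to a bounded family. So they define a geometrically integral surface $\Sigma$ over a non-principal ultrapower $\LLL$ of~$\kk(t)$. By \cite{Lipman}, there exist $W$, $H$ and $c$ for~$\Sigma$. These data are given by finitely many polynomials, and so they come from data $W_i\to\Sigma_i$ and $H_i$ over~$\kk(t)$. All the required properties except regularity are constructible, and hence hold for almost all~$i$.

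The element $t$ is a $p$-basis of both $\kk(t)$ and $\LLL$, and the derivation $d/dt$ of $\LLL$ is the ultrapower of that of~$\kk(t)$. By Zariski's criterion~\cite{Zariski}, an affine variety over either field is regular if and only if the following matrix has rank equal to the codimension at all its points: the matrix of derivatives of its equations with respect to the coordinates and~$t$. On the charts of $W$ this condition is expressed by finitely many polynomial identities. So $W_i$ is regular for almost all $i$, a contradiction.
\end{proof}

\begin{lemma}\label{lemma:Izumi}
Let $\mu\colon\tilde W\to W$ be a birational morphism of regular projective surfaces over a field, and let $H$ be very ample on~$W$. Let $E\subset\tilde W$ be a prime divisor, and let $\lambda-1$ be its coefficient in $K_{\tilde W}-\mu^*K_W$. Then $\ord_E(\mu^*\Theta)\le\lambda\,(\Theta\cdot H)$ for every effective $\QQ$-divisor $\Theta$ on~$W$.
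\end{lemma}

\begin{proof}
The coefficients and multiplicities of $\Theta$ do not exceed $\Theta\cdot H$. This settles the case when $E$ is not exceptional. Otherwise, factor $\mu$ into blow ups of closed points. Let $e_j$ be the coefficient of $E$ in the total transform of the $j$-th exceptional curve. Then $\lambda-1=\sum e_j$ and $\ord_E(\mu^*\Theta)=\sum m_je_j$, where $m_j\le\Theta\cdot H$ are multiplicities of the strict transforms of~$\Theta$.
\end{proof}

Set
\[
N_1=2(1*T_1)^3,\qquad c=c(N_1,p),\qquad u=4cN_1+1,\qquad T_2=u*T_1.
\]
Note that $T_2\ge T_1*T_1$.

\begin{proposition}\label{proposition:surfaces}
Suppose that $d(T_1)=d(T_2)=2$. Then the fibration $\KKK$ given by Lemma~\ref{lemma:fibration} for $t=T_1$ is negative.
\end{proposition}

\begin{proof}
Write $\KKK=\kk(B)$, where $B$ is a smooth projective curve. Suppose first that the map $Y\dashrightarrow B$ has only finitely many points of indeterminacy. Compose it with a finite map $B\to\PP^1$. Two members of the resulting pencil are $\QQ$-Cartier and have finite intersection, so they are disjoint. Hence $Y\to B$ is a morphism. Its generic fiber is regular and has big anticanonical class, as required.

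Thus we may assume that the map is undefined along a curve~$\Gamma$. As $Y$ is smooth at the generic point of $\Gamma$, we have $B\cong\PP^1$ and $\KKK=\kk(t)$. Let $S_0$ be the divisor of poles of~$t$. Since $\KKK$ is algebraically closed in $\kk(Y)$, the function $t$ is not a $p$-th power. So $\kk(Y)$ is separable over $\KKK$, and the surface $Z$ is defined over~$\KKK$. It is the divisor of zeros of $\beta=t-t(x)$; in particular, $Z\sim S_0$.

Since $d(T_2)<3$, some non-zero $s\in R_a$ has order at least $T_2a$ at~$x$. By Corollary~\ref{corollary:propagation}, it has order at least $ua$ along~$Z$. Therefore
\begin{equation}\label{eq:gap}
L\sim_{\QQ}uS_0+D'
\end{equation}
for an effective $\QQ$-divisor $D'$, which can be chosen over~$\kk$.

\smallskip
\emph{Step 1: the degree of $Z$ is bounded.}
Let $a$ be sufficiently divisible. By~\eqref{eq:gap} there is a non-zero $\sigma\in H^0(\frac a2D-aS_0)$ defined over~$\kk$; it does not vanish on~$Z$. The space $R_a$ contains $\sigma\beta^jR_{a/2}$ for $0\le j<a$. So the quotient of $R_a$ by the functions of order at least $a$ along $Z$ has dimension at least
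\[
a\cdot\dim\big(R_{a/2}|_Z\big)=\tfrac18(L^2\cdot Z)a^3+O(a^2).
\]
By Corollary~\ref{corollary:propagation}, this dimension is at most $\frac16(1*T_1)^3a^3+O(a^2)$. Hence $L^2\cdot Z\le N_1$.

The system $|L|$ maps $Z$ birationally onto a surface of degree at most $N_1$ over~$\KKK$. Let $W$, $H$, and $M$ be given for this surface by Lemma~\ref{lemma:resolution}.

\smallskip
\emph{Step 2: a horizontal valuation.}
Resolve the pencil $|S_0,Z|$ defined by $t$ over the two-dimensional regular local ring $\OO_{Y,\Gamma}$, by successively blowing up its base points. Let $E$ be the last exceptional divisor, and let $a_E$ be its discrepancy over~$Y$. The function $t$ is non-constant on~$E$. Thus $\ord_E$ is a divisorial valuation of $\kk(Y)$ over~$\KKK$. The pencil has multiplicity at least $1$ at each blown up point. So the computation in the proof of Lemma~\ref{lemma:Izumi} gives $1\le a_E\le\ord_E(S_0)$, and
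\begin{equation}\label{eq:first}
a_E+1\le 2\ord_E(S_0).
\end{equation}

\smallskip
\emph{Step 3: the number $m$ is bounded.}
Choose a regular projective surface $\tilde W$ over $\KKK$ that contains $E$ as a curve and has birational morphisms $\mu\colon\tilde W\to W$ and $\tilde W\to Z$. Let $\rho\colon\tilde W\to Y$ be the induced morphism of schemes. The divisor $\rho^*L$ is nef, and $\rho^*L-\mu^*M$ is $\QQ$-linearly equivalent to an effective divisor. Hence
\[
\rho^*L\cdot\mu^*H\le c\,\rho^*L\cdot\mu^*M\le c\,L^2\cdot Z\le cN_1.
\]
Define $\lambda$ as in Lemma~\ref{lemma:Izumi}. The divisor $\Theta=\rho^*(uS_0+D')$ is effective and nef, so $\Theta\le\mu^*\mu_*\Theta$ by the negativity lemma. Now Lemma~\ref{lemma:Izumi} gives
\begin{equation}\label{eq:second}
u\ord_E(S_0)\le cN_1\lambda.
\end{equation}

Since $Y$ is terminal, one has $K_{\tilde W}=\rho^*K_Y+\Delta$, where $\Delta\ge 0$ and $E$ has coefficient $a_E$ in~$\Delta$. Put $\Xi=\frac1m\rho^*D-\Delta$. Then $K_{\tilde W}+\Xi\sim_{\QQ}0$, and so
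\[
K_{\tilde W}+\Xi=\mu^*(K_W+\mu_*\Xi).
\]
Compare the coefficients of $E$, and apply Lemma~\ref{lemma:Izumi} to $\frac1m\mu_*\rho^*D\ge\mu_*\Xi$. We obtain
\begin{equation}\label{eq:third}
\lambda-1-a_E\le cN_1\lambda/m.
\end{equation}
If $m\ge 2cN_1$, then \eqref{eq:third}, \eqref{eq:first} and~\eqref{eq:second} yield
\[
\lambda\le 2(a_E+1)\le 4\ord_E(S_0)\le 4cN_1\lambda/u<\lambda,
\]
which is absurd. Thus $m<2cN_1<u$.

\smallskip
\emph{Step 4: adjunction.}
By~\eqref{eq:gap} we have $uZ^2\cdot L\le L^2\cdot Z$. The threefold $Y$ is smooth in codimension $2$, so adjunction on the normalization of $Z$ over $\KKK$ gives
\[
K_{\tilde W}\cdot\rho^*L\le(K_Y+Z)\cdot Z\cdot L\le\Big(\frac1u-\frac1m\Big)L^2\cdot Z<0.
\]
Therefore $K_{\tilde W}$ is not pseudo-effective.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:Fano}}]
Recall that $1\le d(9)\le d(T_1)\le d(T_2)\le 3$. If $d(T_2)=3$, then no non-zero element of $R_a$ has order at least $T_2a$ at~$x$. This implies $L^3\le T_2^3$, so the first alternative holds with $N(p)=T_2^3$. Otherwise either $d(T_1)=1$, or $d(T_1)=d(T_2)=2$. Then the second alternative holds by Lemma~\ref{lemma:fibration} and Propositions~\ref{proposition:curves} and~\ref{proposition:surfaces}.
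\end{proof}

\section{Equivariant models}\label{section:MMP}

In this section we reduce Theorem~\ref{theorem:main} to the cases considered above. We use the Minimal Model Program for three-dimensional klt pairs over perfect fields of characteristic $p\ge 5$: the cone, contraction, and base point free theorems, the existence of flips, and termination with scaling. See \cite{HW} and the references therein. We need no equivariant version of these results, because section rings are canonical.

\begin{proposition}\label{proposition:MMP}
Let $X$ be a smooth projective threefold over $\FFF_q$, and let $X\to B$ be a contraction, where $B$ is a point or a curve. Suppose that $K_X$ is not pseudo-effective over~$B$. Let $G$ be a finite group of birational selfmaps of $X$ over~$B$. Then one of the following holds.
\begin{enumerate}
\item The group $G$ preserves a negative fibration of transcendence degree greater than $\dim B$.
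\item The group $G$ acts biregularly on a model $X^+\to B$ of $X$ such that $X^+_{\kk}$ is the relative anticanonical model of a projective threefold $Y\to B_{\kk}$. Here $Y$ has terminal $\QQ$-factorial singularities, and $-K_Y$ is relatively semiample and big.
\end{enumerate}
\end{proposition}

\begin{proof}
All positivity notions and section algebras below are relative over~$B$. Choose a normal projective model $X'\to B$ on which $G$ acts biregularly, and a $G$-invariant ample Cartier divisor $H$ on it. We also write $H$ for its pull-backs and their push-forwards. For rational $t>0$, let $\mathcal{R}(t)$ be the section algebra of $K+tH$ on a resolution of $X'$, taken in sufficiently divisible degrees. It does not depend on the resolution, so $G$ acts on it.

Extend scalars to $\kk$, and take a terminal $\QQ$-factorial minimal model over~$X'$. Its canonical class is semiample over $X'$, so $K+tH$ is nef for large~$t$. On this model $H$ is nef and big. Hence each $tH$ is $\QQ$-linearly equivalent to a big boundary defining a klt pair. Run the $K$-Minimal Model Program over $B$ with scaling of~$H$. It ends with a Mori fiber space, and the last scaling number $t_0$ is positive and rational.

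Let $Y$ be the first model in this sequence on which $K+t_0H$ is nef. Then $K_Y+t_1H$ is nef for some rational $t_1>t_0$, and all steps leading to $Y$ are $(K+tH)$-non-positive for $t\le t_1$. So $\mathcal{R}(t_i)$ is the section algebra of $K_Y+t_iH$ for $i=0,1$. Both divisors are semiample by the base point free theorem, and $K_Y+t_0H$ is not big.

Let $Y\to T$ be the contraction defined by $K_Y+t_0H$. Its base $T=\operatorname{Proj}\mathcal{R}(t_0)$ is defined over $\FFF_q$ and has an action of~$G$. Over $T$ one has $-K_Y\sim_{\QQ}t_0H$, and this divisor is big. If $\dim T>\dim B$, we obtain the first case. Otherwise $T=B$, and
\[
K_Y+t_1H\sim_{\QQ}(t_1/t_0-1)(-K_Y)
\]
over~$B$. We obtain the second case with $X^+=\operatorname{Proj}\mathcal{R}(t_1)$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\textup{\ref{theorem:main}}]
If $X$ is birational to $C\times\PP^2$, then $\Bir(X)$ is not Jordan by Example~\ref{example:product}. Suppose that $X$ is not of this form, and let $G\subset\Bir(X)$ be finite. We will find an abelian $p$-subgroup of $G$ of index bounded in terms of~$X$. The intersection of its conjugates is then normal and also has bounded index.

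We may assume that $X$ is smooth and projective. If $K_X$ is pseudo-effective, then $X$ has a minimal model, and $|G|$ is bounded by Lemma~\ref{lemma:minimal}. Otherwise apply Proposition~\ref{proposition:MMP} with $B$ a point. In its second case, apply Theorem~\ref{theorem:Fano} to~$Y$. Under the first alternative of that theorem, $G$ acts faithfully on the $\FFF_q$-vector space $H^0(X^+,-mK_{X^+})$. This space has dimension at most $N(p)+3$, so $|G|$ is bounded. Under the second alternative, we get a negative fibration of $X_{\kk}$ preserved by $G$ and by the Galois group. It descends to~$\FFF_q$.

Thus we may assume that $G$ preserves a negative fibration of~$X$. If it is a conic fibration, we conclude by Proposition~\ref{proposition:CB}. Otherwise it is the function field of a curve $B$, and by Lemma~\ref{lemma:curves} we may assume that $G$ acts trivially on~$B$. Resolve the map $X\dashrightarrow B$, and apply Proposition~\ref{proposition:MMP} over~$B$. In the first case $G$ preserves a conic fibration, and we are done as before.

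In the second case $G$ acts on the generic fiber of $X^+\to B$, which satisfies the assumptions of Proposition~\ref{proposition:DP}. So $G$ has a $p$-subgroup $P$ of bounded index that either is abelian or preserves a conic fibration of~$X$. In the latter case we apply Proposition~\ref{proposition:CB} to~$P$.
\end{proof}

\end{document}
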